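\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{mathtools, amssymb}
\usepackage[paper=a4paper, margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\let\ot\otimes
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\def\br{\underline{\mathrm R}}

\title[Border rank beyond the sum of the dimensions]{Balanced decompositions of tensors:\\ explicit border rank bounds\\ beyond the sum of the dimensions}
\author{Claude}
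\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Linear flattenings, even when combined with border substitution, cannot prove that a tensor in $\CC^n\ot\CC^n\ot\CC^c$ has border rank greater than $c+2n+2$. Their gain over the trivial bound $c$ is thus at most linear in $n$. We construct explicit tensors for which the gain is polynomially superlinear. For every $c$ with $n\leq c\leq n^{2-o(1)}$ they have border rank at least $c+(nc)^{1/2-o(1)}$, which is $c+n^{3/2-o(1)}$ at the top of the range. The entries are $0,\pm1$ and are computable in polynomial time. The proof rescales an arbitrary border rank decomposition so that its unknown part becomes evenly spread, while most of the tensor barely moves. As an application, we obtain explicit algebras that are far from smoothable.
\end{abstract}

\maketitle
\vspace{-1.2em}
\begin{flushright}
\small{\itshape ``When you have eliminated the impossible,\\ whatever remains, however improbable, must be the truth.''}\par\smallskip
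-- The Sign of the Four
\end{flushright}

\section{Introduction}
\label{sec:intro}

The \emph{border rank} $\br(T)$ of a tensor $T$ is the least $r$ for which $T$ is a limit of sums of $r$ simple tensors. It measures the number of multiplications needed to approximate a bilinear map, and it governs the exponent of matrix multiplication; see \cite{BCS, Lan} for background. A system of $c$ linearly independent bilinear forms in $n+n$ variables, that is, a tensor in $\CC^n\ot\CC^n\ot\CC^c$ with independent slices, has border rank at least $c$. For $n\leq c\leq n^2$, a general such system has border rank of order $n^2$. Proving that a \emph{specific} system needs many more than $c$ multiplications is an old and basic problem.

Progress has come mostly from two tools. Koszul flattenings \cite{LO} give bounds close to $2n$ when $c=n$. Landsberg and Micha{\l}ek \cite{LM} combined them with border substitution to reach $2.02n$, and Lovitz \cite{Lov} recently obtained $3n-o(n)$ with the same two ingredients. Both tools are close to exhausted. Linear flattenings are subject to the cactus barrier \cite{Gal, EGOW, GMOW, Buc}, and substitution gains only one unit per dimension removed. In format $a\times b\times c$, no combination of them can prove a bound greater than
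\begin{equation}
\label{eq:barrier}
a+b+c+2,
\end{equation}
as we recall in Section~\ref{sec:linear}. In the cubic format, passing this threshold is the first open question of \cite{Lov}.

Dole\v{z}\'alek and Micha{\l}ek \cite{DM} showed that nonlinear constructions can detect more than linear ones. Their Kronecker-Koszul flattenings give determinantal equations that separate secant varieties from cactus varieties; see \cite{DJOSS} for further developments and \cite{Man} for a strengthening of border apolarity. The separation in \cite{DM} occurs at minimal border rank. It leaves open whether nonlinear arguments can prove \emph{large} lower bounds. To our knowledge, all published bounds for explicit complex tensors in $\CC^n\ot\CC^n\ot\CC^c$ have the form $c+O(n)$.

Our main result replaces $O(n)$ by a higher power of $n$.

\begin{theorem}
\label{thm:intro}
There is a deterministic algorithm which, given a sufficiently large $n$, computes in time polynomial in $n$ a list of $N=n^{2-o(1)}$ linearly independent $n\times n$ matrices with entries in $\{0,1,-1\}$ having the following property. If $n\leq c\leq N$ and the slices of $T\in\CC^n\ot\CC^n\ot\CC^c$ span a $c$-dimensional subspace of the span of these matrices, then
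\[
\br(T)\geq c+n^{1/2-o(1)}\sqrt c.
\]
In particular, the tensor formed by all $N$ matrices has border rank at least $N+n^{3/2-o(1)}$.
\end{theorem}

The $o(1)$ terms depend only on $n$, and they are $O(\log\log n/\sqrt{\log n})$. As soon as $c\geq n^{1+\varepsilon}$, the first $c$ matrices form an explicit tensor whose excess $\br(T)-c$ is larger, by a power of $n$, than any excess provable by linear flattenings and substitution. We stress that it is the excess which is superlinear, and that it is superlinear in the two smaller dimensions. We do not obtain a bound superlinear in the largest dimension.

Broadly speaking, the method is as follows. A decomposition of length $r=c+e$ places the space of slices $W\subset A\ot B$ inside an $r$-dimensional space $U$ spanned by matrices $a_i\ot b_i$. The vectors $a_i\ot a_i\ot b_i$ show that the two natural copies of $A\ot U$ in $A\ot A\ot B$ meet in dimension at least $r$. This is the $(210)$-test of border apolarity \cite{BB, CHL}. If $W$ is sufficiently pseudorandom, it should contribute little to the intersection, so the $e$ unknown directions of $U$ have to account for nearly all of it. If these directions are evenly spread over $B$, they account for only about $e^2/n$ dimensions, which forces $e\gtrsim\sqrt{nc}$.

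The obstacle is that the unknown directions need not be spread at all, and then the test is passed for trivial reasons (Example~\ref{ex:trivial}). We remove this obstacle in Proposition~\ref{prop:balance} by maximizing a \emph{difference} of two log-determinant potentials, one attached to $U$ and a truncated one attached to $W$. The maximizer is a change of coordinates which spreads the unknown directions and almost fixes most of $W$. Balancing by log-determinants goes back to Kempf and Ness \cite{KN}, and is familiar in complexity theory from the work of Forster \cite{For} and Gurvits \cite{Gur}. Lovitz \cite{Lov} uses it to sharpen the barrier for flattenings. The new point here is to balance only the complement of $W$.

This leads to a general criterion, Theorem~\ref{thm:main}. In Section~\ref{sec:applications} we verify it for explicit tensors assembled from standard pseudorandom objects, which proves Theorem~\ref{thm:intro}. We then deduce a quantitative nonsmoothability statement in Corollary~\ref{cor:algebra}.

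\section{Preliminaries \& notation}
\label{sec:preliminaries}

All vector spaces are finite-dimensional complex Hermitian spaces, and $X^*$ denotes the adjoint of a linear map $X$. We write $\|X\|$ for the operator norm and $\|X\|_2$ for the Hilbert-Schmidt norm. For Hermitian operators, $X\leq Y$ means that $Y-X$ is positive semidefinite, and $X_+$ is obtained from $X$ by replacing the negative eigenvalues with zero. If $X$ acts on $H\ot B$, then $\tr_BX$ is its partial trace, an operator on $H$. Projections are always orthogonal.

We regard a tensor as a linear map $T\colon C\to A\ot B$. Its rank is at most $r$ if and only if $\im T$ lies in the span of $r$ vectors $a_i\ot b_i$. Its border rank is at least $\dim\im T$, and does not change when $A$ and $B$ are enlarged. We call $T$ \emph{isometric} if $T^*T=I$. In that case $P=TT^*$ is the projection onto $\im T$, and
\[
\Phi_T(Y):=T^*(I_A\ot Y)T
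\]
is a completely positive unital map from operators on $B$ to operators on $C$. For any space $H$ we also write $\Phi_T$ for $\id\ot\Phi_T$, which sends operators on $H\ot B$ to operators on $H\ot C$.

For an operator $X$ on $A\ot B$ and $i\in\{1,2\}$, we let $X_{(i)}$ be the operator on $A\ot A\ot B$ which acts as $X$ on the $i$-th copy of $A$ together with $B$, and as the identity on the other copy. Then
\begin{equation}
\label{eq:overlap}
\tr\bigl(X_{(1)}X_{(2)}\bigr)=\tr\bigl((\tr_AX)^2\bigr).
\end{equation}

We will use the following standard facts, for which we refer to \cite{HJ}.
\begin{enumerate}
\item[(F1)] If $X\leq Y$, then the $j$-th largest eigenvalue of $X$ is at most that of $Y$. In particular, if $X\leq\theta I+X'$ with $\theta>0$ and $X'\geq0$, then at most $\tr X'/\theta$ eigenvalues of $X$ exceed $2\theta$.
\item[(F2)] A map $M$ with at most $k$ singular values greater than $t$ is the sum of a map of norm at most $t$ and a map of rank at most $k$. One may always take $k=\|M\|_2^2/t^2$.
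\item[(F3)] If $0\leq X\leq X'$ and $0\leq Y\leq Y'$, then $\tr(XY)\leq\tr(X'Y')$.
\item[(F4)] The entrywise product of positive semidefinite matrices satisfies $\det(X\circ Y)\geq\det X\det Y$ (Oppenheim's inequality).
\item[(F5)] If $0\leq G\leq I$, then the compression of $G$ to any subspace has determinant at least $\det G$ (by eigenvalue interlacing).
\end{enumerate}

\section{Balanced decompositions}
\label{sec:construction}

\subsection{Balancing the excess}

We consider a tensor $T\colon C\to A\ot B$ and fix:
\begin{itemize}
\item real numbers $e>0$ and $\alpha,\beta>1$;
\item a continuous function $\chi\colon[0,\infty)\to[0,1]$ vanishing near $0$, and $h(x):=\chi(x)/x$ with $h(0):=0$.
\end{itemize}
Let $\mathcal G$ be the compact set of pairs $G=(G_A,G_B)$ of Hermitian operators on $A$ and $B$ such that
\[
0\leq G_A\leq I,\qquad 0\leq G_B\leq I,\qquad \tr(I-G_A)\leq e/\alpha,\qquad \tr(I-G_B)\leq e/\beta.
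\]
To $G\in\mathcal G$ we attach the operators
\[
g:=(G_A\ot G_B)^{1/2},\qquad S_G:=T^*g^2T,\qquad Q_G:=gT\,h(S_G)\,T^*g.
\]
They depend continuously on $G$ and $T$. Note that $Q_G=KK^*$, where $K=gT\,h(S_G)^{1/2}$ satisfies $K^*K=\chi(S_G)$. Therefore
\begin{equation}
\label{eq:Q}
0\leq Q_G\leq I,\qquad \im Q_G\subset g(\im T),\qquad \tr Q_G=\tr\chi(S_G).
\end{equation}

Intuitively, $g$ is a change of coordinates which shrinks only a few directions of $A$ and $B$. The operator $Q_G$ is a softened projection onto the rescaled slices, in which the cutoff $\chi$ discards the slices that were shrunk too much. The number $e$ is a budget for the discarded slices together with the unknown directions of a decomposition.

\begin{proposition}
\label{prop:balance}
Let $r$ be an integer with $\br(T)\leq r\leq\min(\dim A,\dim B)$. Assume that
\begin{equation}
\label{eq:budget}
r-\tr\chi(S_G)<e\qquad\text{for all }G\in\mathcal G.
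\end{equation}
Then there exist $G\in\mathcal G$ and a projection $\Pi$ on $A\ot B$ such that:
\begin{enumerate}
\item $\Pi_{(1)}$ and $\Pi_{(2)}$ both act as the identity on some $r$-dimensional subspace of $A\ot A\ot B$;
\item the operator $J:=\Pi-Q_G$ satisfies
\[
0\leq J\leq I,\qquad \tr J\leq e,\qquad \tr_BJ\leq\alpha I,\qquad \tr_AJ\leq\beta I.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
First suppose that $\im T$ lies in $U=\operatorname{span}(a_1\ot b_1,\dots,a_r\ot b_r)$, where the $a_i$ are linearly independent and so are the $b_i$. Let $R_A$, $R_B$ and $R$ be the injective maps on $\CC^r$ sending the $i$-th basis vector to $a_i$, $b_i$ and $a_i\ot b_i$, respectively. Let $f$ be an antiderivative of $h$. For pairs $G\in\mathcal G$ of invertible operators put
\[
\Psi(G):=-\log\det(R^*g^2R)+\tr f(S_G)+\alpha\log\det G_A+\beta\log\det G_B.
\]
We have $R^*g^2R=(R_A^*G_AR_A)\circ(R_B^*G_BR_B)$. By (F4) and (F5),
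\[
\det(R^*g^2R)\geq\det(R_A^*R_A)\det(R_B^*R_B)\det G_A\det G_B.
\]
Since $\tr f(S_G)$ is bounded on $\mathcal G$, it follows that
\[
\Psi(G)\leq\mathrm{const}+(\alpha-1)\log\det G_A+(\beta-1)\log\det G_B.
\]
Thus $\Psi$ tends to $-\infty$ when $G_A$ or $G_B$ approaches a singular operator, and so it attains its maximum. We fix a maximizer $G$ and let
\[
\Pi:=gR(R^*g^2R)^{-1}R^*g
\]
be the projection onto $gU$. The $r$ vectors $G_A^{1/2}a_i\ot G_A^{1/2}a_i\ot G_B^{1/2}b_i$ are linearly independent and are fixed by $\Pi_{(1)}$ and $\Pi_{(2)}$. This proves (1). By \eqref{eq:Q} we have $0\leq Q_G\leq\Pi$, hence $0\leq J\leq I$. By \eqref{eq:budget} we have $\tr J<e$.

It remains to bound the partial traces. Let $\sigma:=\tr_AJ\geq0$. For a Hermitian operator $Z$ on $B$, replace $G_B$ by $G_B^{1/2}(I+tZ)G_B^{1/2}$. Then $g^2$ is replaced by $g(I+t\,I\ot Z)g$, and the derivative of $\Psi$ at $t=0$ equals
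\begin{equation}
\label{eq:derivative}
-\tr\bigl(\Pi(I\ot Z)\bigr)+\tr\bigl(Q_G(I\ot Z)\bigr)+\beta\tr Z=\beta\tr Z-\tr(\sigma Z).
\end{equation}
Take $Z=I-G_B$. For $0\leq t\leq1$ the new operator $G_B+t(G_B-G_B^2)$ lies between $G_B$ and $I$, so we stay in $\mathcal G$. Hence \eqref{eq:derivative} is nonpositive, which gives
\[
\beta\tr(I-G_B)\leq\tr\bigl(\sigma(I-G_B)\bigr)\leq\tr J<e.
\]
So the constraint $\tr(I-G_B)\leq e/\beta$ holds strictly. Consequently, for every $v\in B$, the choice $Z=-vv^*$ also keeps us in $\mathcal G$ for small $t\geq0$. Now \eqref{eq:derivative} gives $v^*\sigma v\leq\beta\|v\|^2$, that is, $\tr_AJ\leq\beta I$. The same argument applied to $G_A$ gives $\tr_BJ\leq\alpha I$.

In general, since $\dim A,\dim B\geq r$, the tensor $T$ is a limit of tensors $T_\nu$ of the kind just treated. By compactness of $\mathcal G$, the strict inequality \eqref{eq:budget} holds for $T_\nu$ when $\nu$ is large. For each such $\nu$ we obtain a point of $\mathcal G$, a projection and an $r$-dimensional subspace as in (1). These data range over compact sets, and conditions (1) and (2) are closed. The limit along a convergent subsequence has the required properties.
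\end{proof}

\begin{example}
\label{ex:trivial}
Condition (1) alone is weak. Let $\dim A=n$, pick a unit vector $b_0\in B$, and let $\Pi$ be the projection onto $\im T+A\ot b_0$. Its rank is at most $\dim C+n$, and both $\Pi_{(i)}$ fix the $n^2$-dimensional space $A\ot A\ot b_0$, whatever $T$ is. Here the added directions are as concentrated as possible: the projection onto $A\ot b_0$ has partial trace $n\,b_0b_0^*$ over $A$. This is the behavior that (2) controls.
\end{example}

\subsection{A border rank criterion}

The following definition is an operator analogue of an averaging sampler (cf.~\cite{Zuc}). For $H=\CC$ it says that few slices of $T$ put noticeable weight on a small subspace of $B$.

\begin{definition}
An isometric tensor $T\colon C\to A\ot B$ is an \emph{$(s,\theta,\mu)$-sampler} if the following holds. For every space $H$ and every operator $X$ on $H\ot B$ with $0\leq X\leq I$ and $\tr_BX\leq sI$, there is an operator $X'\geq0$ on $H\ot C$ such that
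\[
\Phi_T(X)\leq\theta I+X'\qquad\text{and}\qquad\tr X'\leq\mu\tr X.
\]
\end{definition}

From now on we fix $\theta:=10^{-3}$.

\begin{theorem}
\label{thm:main}
Let $T\colon C\to A\ot B$ be isometric, $c=\dim C$ and $P=TT^*$. Suppose that for some $s>1$ and $\mu\geq1$:
\begin{enumerate}
\item[(a)] $T$ is an $(s,\theta,\mu)$-sampler;
\item[(b)] $\tr_BP\leq\frac{\theta s}4I$;
\item[(c)] $\|P_{(1)}P_{(2)}\|\leq\frac14$.
\end{enumerate}
If $c\geq(32\mu/\theta)^2s$, then $\br(T)\geq c+\frac1{16}\sqrt{sc}$.
\end{theorem}

\begin{proof}
Put $r:=\br(T)\geq c$ and $e:=\frac18\sqrt{sc}$, and suppose that $r<c+e/2$. The assumption on $c$ reads
\begin{equation}
\label{eq:es}
e/s\geq4\mu/\theta.
\end{equation}

Enlarging $A$ and $B$ preserves the hypotheses. For (a), compress $X$ to the original $H\ot B$. This leaves $\Phi_T(X)$ unchanged and does not increase $\tr_BX$. Condition (b) is unaffected, and the operator in (c) remains supported on the original $A\ot A\ot B$. We may therefore assume $\dim A,\dim B\geq r$.

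\emph{Step 1: balancing.} We take $\alpha:=s$ and $\beta:=e/s$, both greater than $1$. We choose $\chi$ equal to $0$ on $[0,1-4\theta]$ and to $1$ on $[1-2\theta,\infty)$. Let $G\in\mathcal G$, so that $\tr(I-G_A)\leq e/s$ and $\tr(I-G_B)\leq s$. As $1-xy\leq(1-x)+(1-y)$ for $x,y\in[0,1]$, we have
\[
I-S_G\leq T^*\bigl((I-G_A)\ot I\bigr)T+\Phi_T(I-G_B).
\]
By (b), the first summand has trace at most $\theta e/4$. We apply (a) with $H=\CC$ to the second. Together with \eqref{eq:es}, this gives $I-S_G\leq\theta I+E$, where $E\geq0$ and
\[
\tr E\leq\theta e/4+\mu s\leq\theta e/2.
\]
By (F1), at most $e/2$ eigenvalues of $S_G$ are smaller than $1-2\theta$. Hence $\tr\chi(S_G)\geq c-e/2>r-e$, which is \eqref{eq:budget}. Proposition~\ref{prop:balance} now provides $G$ and $\Pi=Q+J$, where $Q=Q_G$.

\emph{Step 2: the image of $Q$ is close to the image of $T$.} Let $C_0\subset C$ be the span of the eigenvectors of $S_G$ with eigenvalue at least $1-4\theta$. Then $\im Q\subset gT(C_0)$. Since $0\leq g\leq I$, we have $(I-g)^2\leq I-g^2$. So every unit vector $w\in T(C_0)$ satisfies
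\[
\|w-gw\|^2\leq w^*(I-g^2)w\leq4\theta.
\]
The sine of the angle between the lines $\CC w$ and $\CC gw$ is thus at most $\delta:=2\sqrt\theta$. Hence every unit vector of $\im Q$ is within distance $\delta$ of $\im P$, and
\begin{equation}
\label{eq:close}
\|Q(I-P)\|=\|(I-P)Q\|\leq\delta.
\end{equation}

\emph{Step 3: four terms.} We expand
\[
\Pi_{(1)}\Pi_{(2)}=Q_{(1)}Q_{(2)}+Q_{(1)}J_{(2)}+J_{(1)}Q_{(2)}+J_{(1)}J_{(2)}
\]
and write each term as an operator of small norm plus an operator of small rank.

For the first term we have
\[
Q_{(1)}Q_{(2)}=Q_{(1)}P_{(1)}P_{(2)}Q_{(2)}+Q_{(1)}(I-P_{(1)})Q_{(2)}+Q_{(1)}P_{(1)}(I-P_{(2)})Q_{(2)}.
\]
By (c) and \eqref{eq:close}, its norm is at most $\frac14+2\delta$.

The second term differs from $Q_{(1)}P_{(1)}J_{(2)}$ by an operator of norm at most $\delta$. Write $P_{(1)}=\tilde T\tilde T^*$, where the isometry $\tilde T$ is $T$ tensored with the identity of the second copy of $A$. Taking this copy as $H$, we get
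\[
(\tilde T^*J_{(2)})(\tilde T^*J_{(2)})^*\leq\tilde T^*J_{(2)}\tilde T=\Phi_T(J).
\]
We know that $0\leq J\leq I$, $\tr_BJ\leq sI$ and $\tr J\leq e$. By (a) and (F1), at most $\mu e/\theta$ singular values of $\tilde T^*J_{(2)}$ exceed $\sqrt{2\theta}$. By (F2), $Q_{(1)}J_{(2)}$ is an operator of norm at most $\delta+\sqrt{2\theta}$ plus an operator of rank at most $\mu e/\theta$. The same holds for the third term, as we see by taking adjoints and exchanging the two copies of $A$.

For the last term, (F3) and \eqref{eq:overlap} give
\[
\|J_{(1)}J_{(2)}\|_2^2=\tr\bigl(J_{(1)}^2J_{(2)}^2\bigr)\leq\tr\bigl(J_{(1)}J_{(2)}\bigr)=\tr\bigl((\tr_AJ)^2\bigr)\leq\beta e=e^2/s.
\]
By (F2), it is an operator of norm at most $\frac14$ plus an operator of rank at most $16e^2/s$.

Altogether $\Pi_{(1)}\Pi_{(2)}=M+M'$, where, using \eqref{eq:es} and $e^2/s=c/64$,
\[
\|M\|\leq\frac12+4\delta+2\sqrt{2\theta}<0.85,\qquad
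\rk M'\leq\frac{2\mu e}\theta+\frac{16e^2}s\leq\frac c{128}+\frac c4<r.
\]
By Proposition~\ref{prop:balance}(1), the operator $\Pi_{(1)}\Pi_{(2)}$ is the identity on an $r$-dimensional subspace. This subspace contains a nonzero $z\in\ker M'$. Then $z=Mz$, contradicting $\|M\|<1$.
\end{proof}

\begin{remark}
\label{rem:subspace}
Conditions (a), (b) and (c) pass to the restriction of $T$ to any subspace $C'\subset C$. For (a) one compresses $X'$ to $H\ot C'$. For (b) and (c) one notes that the new projection $P'$ satisfies $P'\leq P$, and hence $P'=P'P=PP'$.
\end{remark}

\section{Linear flattenings}
\label{sec:linear}

In this section we justify the threshold \eqref{eq:barrier}. Barriers of this kind are known \cite{EGOW, GMOW, Buc, Lov}, and the argument is a variant of the one in \cite{EGOW}. We include it because the comparison with Theorem~\ref{thm:intro} requires the coefficient of $c$ to be exactly one.

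\begin{proposition}
\label{prop:barrier}
Let $\Lambda$ be a linear map from $\CC^a\ot\CC^b\ot\CC^c$ to a space of matrices, and let $\rho$ be the largest rank of $\Lambda$ on simple tensors. Then $\rk\Lambda(T)\leq(a+b+c+2)\rho$ for every $T$.
\end{proposition}

\begin{proof}
Choose a simple tensor $v_0=x_0\ot y_0\ot z_0$ with $\rk\Lambda(v_0)=\rho$, and bases in which
\[
\Lambda=\begin{pmatrix}\Lambda_{11}&\Lambda_{12}\\ \Lambda_{21}&\Lambda_{22}\end{pmatrix},\qquad
\Lambda(v_0)=\begin{pmatrix}I_\rho&0\\0&0\end{pmatrix}.
\]
It suffices to show that $\rk\Lambda_{22}(T)\leq(a+b+c)\rho$. For $v=(x_0+x)\ot(y_0+y)\ot(z_0+z)$ near $v_0$, the bound $\rk\Lambda(v)\leq\rho$ gives
\[
\Lambda_{22}(v)=EF,\qquad\text{where } E=\Lambda_{21}(v),\quad F=\Lambda_{11}(v)^{-1}\Lambda_{12}(v).
\]
Both $E$ and $F$ are power series in $(x,y,z)$ without constant term. We denote their multihomogeneous parts by $E_{ijk}$ and $F_{ijk}$.

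In degree $(2,0,0)$ we get $E_{100}(x)F_{100}(x)=0$. So the generic ranks $\rho'$ and $\rho''$ of these two matrices satisfy $\rho'+\rho''\leq\rho$. In degree $(1,1,1)$ we find that $\Lambda_{22}(x\ot y\ot z)$ is the sum of
\[
E_{100}(x)F_{011}(y,z)+E_{011}(y,z)F_{100}(x)
\]
and the two analogous expressions for $y$ and $z$. The columns of all matrices $E_{100}(x)$ span a space of dimension at most $a\rho'$. The rows of all $F_{100}(x)$ span a space of dimension at most $a\rho''$. Hence the displayed expression, extended linearly, has rank at most $a\rho$ on every tensor. The other two have ranks at most $b\rho$ and $c\rho$.
\end{proof}

A linear flattening proves the bound $\br(T)\geq\rk\Lambda(T)/\rho$, which therefore never exceeds \eqref{eq:barrier}. Border substitution (see \cite{LM, Lov}) bounds $\br(T)$ from below by $j$ plus the least border rank of a restriction of $T$ to codimension $j$ in one factor. Such a step gains $j$ and lowers $a+b+c$ by $j$. So any number of substitutions followed by linear flattenings is still limited by \eqref{eq:barrier}.

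\section{Applications}
\label{sec:applications}

\subsection{Explicit samplers}

Let $q$ be a power of two and let $\xi\colon\FF_q\to\{\pm1\}$ be a nontrivial additive character. We use two known constructions.

The first is the quantum expander of Ambainis and Smith \cite{AS}, with the small-bias set of \cite{AGHP}. Let $B$ have an orthonormal basis $(\mathbf e_x)$ indexed by $x\in\FF_q^m$. For $(u,w)\in\FF_q^m\times\FF_q^m$ define a signed permutation matrix by $W_{u,w}\mathbf e_x=\xi(w\cdot x)\mathbf e_{x+u}$. These matrices form an orthogonal basis of the operators on $B$, and
\[
W_{u,w}^*W_{u',w'}W_{u,w}=\xi(u\cdot w'+u'\cdot w)W_{u',w'}.
\]
For $v=(v_1,v_2)\in\FF_q^2$ let $U_v:=W_{u,w}$, where $(u,w)=(v_1,v_1v_2,\dots,v_1v_2^{2m-1})$, and put
\[
\mathcal E(Y):=q^{-2}\sum_{v\in\FF_q^2}U_v^*YU_v.
\]
If $(u',w')\neq0$, then $W_{u',w'}$ is an eigenvector of $\mathcal E$ with eigenvalue $q^{-2}\sum_v\xi(v_1\pi(v_2))$, for a nonzero polynomial $\pi$ of degree less than $2m$. This eigenvalue is the fraction of $\FF_q$ on which $\pi$ vanishes, so it lies in $[0,2m/q]$. Any operator $X$ on $H\ot B$ is the orthogonal sum of $q^{-m}\tr_BX\ot I$ and an operator with zero partial trace. We conclude that
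\begin{equation}
\label{eq:expander}
\|(\id\ot\mathcal E)(X)\|_2^2\leq q^{-m}\|\tr_BX\|_2^2+4m^2q^{-2}\|X\|_2^2.
\end{equation}

The second is a family of mutually unbiased bases coming from lines in the affine plane, as in \cite{WB}. In the space $\CC^{q^2}$ with basis indexed by $\FF_q^2$, set
\[
\varphi_{i,v}:=q^{-1/2}\sum_{t\in\FF_q}\xi(v_1t)\,\mathbf e_{(t,\,it+v_2)},\qquad i\in\FF_q,\quad v\in\FF_q^2.
\]
For each slope $i$ these vectors form an orthonormal basis. Lines of different slopes meet exactly once, so $|\varphi_{i,v}^*\varphi_{i',v'}|=1/q$ whenever $i\neq i'$.

Fix a set of $k\leq q$ slopes. With $i$ ranging over this set, define
\begin{equation}
\label{eq:V}
V:=k^{-1/2}\sum_{i,v}\mathbf e_{i,v}\,\varphi_{i,v}^*\ot U_v\colon\quad\CC^{q^2}\ot B\longrightarrow\CC^{kq^2}\ot B,
\end{equation}
where $(\mathbf e_{i,v})$ is the standard basis of $\CC^{kq^2}$. This is an isometric tensor, and
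\begin{equation}
\label{eq:PhiV}
\Phi_V(Y)=\frac1k\sum_{i,v}\varphi_{i,v}\varphi_{i,v}^*\ot U_v^*YU_v,\qquad \tr\Phi_V(Y)=q^2\tr Y.
\end{equation}

\begin{lemma}
\label{lem:step}
If $X$ is an operator on $H\ot B$ with $0\leq X\leq I$ and $\tr_BX\leq q^{-2}(\dim B)I$, then
\[
\tr\Bigl(\Phi_V(X)-\tfrac2kI\Bigr)_+\leq2km^2\tr X.
\]
\end{lemma}

\begin{proof}
Write $\Phi_V(X)=\frac1k\sum_iY_i$, where $Y_i=\sum_v\varphi_{i,v}\varphi_{i,v}^*\ot U_v^*XU_v$ and $U_v$ acts on the factor $B$. Clearly $0\leq Y_i\leq I$. The assumptions give $\|X\|_2^2\leq\tr X$ and $\|\tr_BX\|_2^2\leq q^{m-2}\tr X$. For $i\neq i'$, unbiasedness and \eqref{eq:expander} yield
\[
\tr(Y_iY_{i'})=q^2\,\|(\id\ot\mathcal E)(X)\|_2^2\leq(1+4m^2)\tr X\leq5m^2\tr X.
\]

Let $M$ be the block row with entries $k^{-1/2}Y_i^{1/2}$. Then $\Phi_V(X)=MM^*$ has the same nonzero eigenvalues as $M^*M$. The diagonal blocks of $M^*M$ are $Y_i/k$. So $M^*M\leq\frac1kI+D$, where $D$ consists of the off-diagonal blocks, and
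\[
\|D\|_2^2=k^{-2}\sum_{i\neq i'}\tr(Y_iY_{i'})\leq5m^2\tr X.
\]
By (F1) and the inequality $(x-1/k)_+\leq kx^2/4$, we obtain
\[
\tr\Bigl(\Phi_V(X)-\tfrac2kI\Bigr)_+\leq\tr\Bigl(D-\tfrac1kI\Bigr)_+\leq\frac k4\|D\|_2^2\leq2km^2\tr X.\qedhere
\]
\end{proof}

One such step multiplies the number of slices by only $q^2$. We now compose many steps, in the manner of block-source extraction \cite{NZ}. For an integer $L\geq40$ set
\[
q:=2^L,\qquad k:=2000L\leq q,\qquad \mu:=(64000L^3)^L.
\]
For $0\leq j\leq L$ let $B_j$ be the space with basis indexed by $\FF_q^{2L+2j}$, so that $B_j=\CC^{q^2}\ot B_{j-1}$. Let $V_j\colon B_j\to\CC^{kq^2}\ot B_{j-1}$ be the map \eqref{eq:V} with $m=2L+2j-2$. Applying $V_L,\dots,V_1$ in turn, each to the last tensor factor, gives an isometric tensor
\[
T_0\colon B_L\longrightarrow A_0\ot B_0,\qquad A_0:=(\CC^{kq^2})^{\ot L},
\]
with $\Phi_{T_0}=\Phi_{V_L}\circ\dots\circ\Phi_{V_1}$.

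\begin{lemma}
\label{lem:compose}
The tensor $T_0$ is a $(q^{2L-2},\theta,\mu)$-sampler.
\end{lemma}

\begin{proof}
Let $X_0$ act on $H\ot B_0$, with $0\leq X_0\leq I$ and $\tr_{B_0}X_0\leq q^{-2}(\dim B_0)I$. Define
\[
X_j:=\Bigl(\Phi_{V_j}(X_{j-1})-\tfrac2kI\Bigr)_+,\qquad 1\leq j\leq L.
\]
By induction $0\leq X_j\leq\Phi_{V_j}(X_{j-1})\leq I$, and by \eqref{eq:PhiV}
\[
\tr_{B_j}X_j\leq q^2\tr_{B_{j-1}}X_{j-1}\leq q^{-2}(\dim B_j)I.
\]
Thus Lemma~\ref{lem:step} applies at every step. Since $m\leq4L$, it gives $\tr X_j\leq64000L^3\tr X_{j-1}$, and so $\tr X_L\leq\mu\tr X_0$. Moreover $\Phi_{V_j}(X_{j-1})\leq\frac2kI+X_j$, and all the maps $\Phi_{V_j}$ are positive and unital. Therefore $\Phi_{T_0}(X_0)\leq\frac{2L}kI+X_L=\theta I+X_L$.
\end{proof}

\subsection{Tensors with superlinear excess}

To secure the two remaining hypotheses of Theorem~\ref{thm:main}, we take the Kronecker product of every slice with an identity matrix. Put
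\[
p:=64q,\qquad \omega:=p^{-1/2}\sum_{i=1}^p\mathbf e_i\ot\mathbf e_i,\qquad A:=A_0\ot\CC^p,\qquad B:=B_0\ot\CC^p,
\]
and define $T_L\colon B_L\to A\ot B$ by $T_L(z):=T_0(z)\ot\omega$.

\begin{lemma}
\label{lem:final}
The isometric tensor $T_L$ satisfies conditions \textup{(a)}, \textup{(b)} and \textup{(c)} of Theorem~\ref{thm:main} with $s:=64q^{2L-1}$ and $\mu$ as above.
\end{lemma}

\begin{proof}
Let $X$ act on $H\ot B_0\ot\CC^p$, with $0\leq X\leq I$ and $\tr_BX\leq sI$. The operator $\bar X:=\frac1p\tr_{\CC^p}X$ satisfies
\[
0\leq\bar X\leq I,\qquad \tr_{B_0}\bar X\leq\frac spI=q^{2L-2}I,\qquad \tr\bar X\leq\tr X.
\]
As $\Phi_{T_L}(X)=\Phi_{T_0}(\bar X)$, condition (a) follows from Lemma~\ref{lem:compose}.

The projection $P=T_LT_L^*$ is dominated by the projection $\Omega:=I_{A_0\ot B_0}\ot\omega\omega^*$. Hence
\[
\tr_BP\leq\tr_B\Omega=\frac{q^{2L}}pI=\frac s{4096}I\leq\frac{\theta s}4I,
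\]
which is (b). For (c), note that for $x,y\in\CC^p$ the inner product of $p^{-1/2}\sum_i\mathbf e_i\ot x\ot\mathbf e_i$ with $p^{-1/2}\sum_iy\ot\mathbf e_i\ot\mathbf e_i$ equals $x^*y/p$. Thus $\|P_{(1)}P_{(2)}\|\leq\|\Omega_{(1)}\Omega_{(2)}\|=1/p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $n_L:=2^{36}\mu^2q^{2L+1}$. This number is at least as large as each of
\[
\dim A=64k^Lq^{2L+1},\qquad \dim B=64q^{2L+1},\qquad (32\mu/\theta)^2s=64\cdot32000^2\mu^2q^{2L-1}.
\]
Given $n\geq n_{40}$, choose the largest $L$ with $n_L\leq n$. Both $\log_2n_L$ and $\log_2n_{L+1}$ are $2L^2+O(L\log L)$, hence so is $\log_2n$. It follows that
\[
N:=\dim B_L=2^{4L^2}=n^{2-o(1)}\qquad\text{and}\qquad s=2^{2L^2-L+6}=n^{1-o(1)},
\]
where the error terms are $O(\log L/L)$.

Our matrices are the images of the $N$ basis vectors of $B_L$ under $(kq)^{L/2}p^{1/2}\,T_L$, padded with zeros to size $n\times n$. They are linearly independent because $T_L$ is an isometry. Each map $q^{1/2}\varphi_{i,v}^*\ot U_v$ sends a basis vector to zero or to a basis vector with a sign. So every entry of our matrices is $0$ or $\pm1$, and it is found by following one basis vector through $L$ such maps. The field $\FF_q$ has $n^{o(1)}$ elements and may be constructed by exhaustive search. Hence all entries are computed in time polynomial in $n$.

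Finally, let the slices of $T$ span a subspace of dimension $c\geq n$ of the span of these matrices. Up to padding and a change of basis in the third factor, $T$ is the restriction of $T_L$ to a $c$-dimensional subspace of $B_L$. We have $c\geq n_L\geq(32\mu/\theta)^2s$. By Lemma~\ref{lem:final}, Remark~\ref{rem:subspace} and Theorem~\ref{thm:main},
\[
\br(T)\geq c+\tfrac1{16}\sqrt{sc}=c+n^{1/2-o(1)}\sqrt c.\qedhere
\]
\end{proof}

\subsection{Algebras far from smoothable}

A finite commutative algebra is smoothable if and only if the border rank of its structure tensor equals its dimension \cite{BL}. In \cite{DM} this is used to prove nonsmoothability of various algebras, including some with Hilbert function $(1,d,e)$. Theorem~\ref{thm:intro} gives explicit algebras of this shape which remain nonsmoothable after any enlargement whose size is linear in the embedding dimension.

\begin{corollary}
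\label{cor:algebra}
For large $n$ one can compute in polynomial time the multiplication table of a graded commutative algebra $R$ with Hilbert function $(1,2n,N)$, $N=n^{2-o(1)}$, such that every smoothable algebra surjecting onto $R$ has dimension at least $\dim R+n^{3/2-o(1)}$.
\end{corollary}

\begin{proof}
Let $M_1,\dots,M_N$ be the matrices of Theorem~\ref{thm:intro}, and let $T$ be the tensor they form. Let $R$ have the basis $1,x_1,\dots,x_n,y_1,\dots,y_n,z_1,\dots,z_N$. Set $x_iy_j=y_jx_i=\sum_l(M_l)_{ij}z_l$, and let all other products of basis elements different from $1$ be zero. If $R'$ surjects onto $R$, then $T$ is a restriction of the structure tensor of $R'$. If $R'$ is also smoothable, we get $\dim R'\geq\br(T)\geq N+n^{3/2-o(1)}$. It remains to note that $\dim R=N+2n+1$.
\end{proof}

\section{Future directions}

\subsection{Larger bounds}

The exponent $3/2$ comes from the term $J_{(1)}J_{(2)}$ in the proof of Theorem~\ref{thm:main}. That estimate uses only the size and the spread of the excess, and it gives no information once $e^2\geq c\dim B$. A better sampler would therefore improve only the $o(1)$ terms.

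\begin{question}[beyond the square root]
Are there explicit tensors in $\CC^n\ot\CC^n\ot\CC^c$ of border rank at least $c+n^{3/2+\varepsilon}$?
\end{question}

\subsection{Equations and other fields}

Our proof shows that certain tensors lie outside a secant variety, but it does not exhibit a polynomial separating them from it.

\begin{question}[determinantal form]
Is the bound of Theorem~\ref{thm:intro} witnessed by minors of a Kronecker-Young flattening \cite{DM} of moderate degree?
\end{question}

\begin{question}[positive characteristic]
Is there an analogue of Proposition~\ref{prop:balance} in which filtrations replace Hermitian metrics, and which gives similar bounds over a fixed finite field?
\end{question}

\begin{thebibliography}{DJOSS26}

\bibitem[AGHP92]{AGHP}
N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta, \emph{Simple constructions of almost $k$-wise independent random variables}, Random Structures Algorithms 3 (1992).

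\bibitem[AS04]{AS}
A.~Ambainis and A.~Smith, \emph{Small pseudo-random families of matrices: derandomizing approximate quantum encryption}, Proceedings of RANDOM 2004.

\bibitem[BL16]{BL}
M.~Bl\"aser and V.~Lysikov, \emph{On degeneration of tensors and algebras}, Proceedings of MFCS 2016; arXiv:1606.04253.

\bibitem[BB21]{BB}
W.~Buczy\'nska and J.~Buczy\'nski, \emph{Apolarity, border rank, and multigraded Hilbert scheme}, Duke Math. J. 170 (2021).

\bibitem[Buc26]{Buc}
J.~Buczy\'nski, \emph{Cactus barriers}, arXiv:2602.11309.

\bibitem[BCS97]{BCS}
P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi, \emph{Algebraic complexity theory}, Springer, 1997.

\bibitem[CHL23]{CHL}
A.~Conner, A.~Harper and J.~M.~Landsberg, \emph{New lower bounds for matrix multiplication and $\det_3$}, Forum Math. Pi 11 (2023).

\bibitem[DJOSS26]{DJOSS}
M.~Dole\v{z}\'alek, J.~Jagie{\l}{\l}a, P.~Oszer, T.~Seynnaeve and C.~Stastny, \emph{Geometric and homological interpretations of tensor flattenings}, arXiv:2610.17875.

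\bibitem[DM26]{DM}
M.~Dole\v{z}\'alek and M.~Micha{\l}ek, \emph{Nonlinear methods for tensors: determinantal equations for secant varieties beyond cactus}, arXiv:2602.12762.

\bibitem[EGOW18]{EGOW}
K.~Efremenko, A.~Garg, R.~Oliveira and A.~Wigderson, \emph{Barriers for rank methods in arithmetic complexity}, Proceedings of ITCS 2018.

\bibitem[For02]{For}
J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. 65 (2002).

\bibitem[Ga{\l}17]{Gal}
M.~Ga{\l}\c{a}zka, \emph{Vector bundles give equations of cactus varieties}, Linear Algebra Appl. 521 (2017).

\bibitem[GMOW19]{GMOW}
A.~Garg, V.~Makam, R.~Oliveira and A.~Wigderson, \emph{More barriers for rank methods, via a ``numeric to symbolic'' transfer}, Proceedings of FOCS 2019; arXiv:1904.04299.

\bibitem[Gur04]{Gur}
L.~Gurvits, \emph{Classical complexity and quantum entanglement}, J. Comput. System Sci. 69 (2004).

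\bibitem[HJ13]{HJ}
R.~A.~Horn and C.~R.~Johnson, \emph{Matrix analysis}, second edition, Cambridge University Press, 2013.

\bibitem[KN79]{KN}
G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979.

\bibitem[Lan17]{Lan}
J.~M.~Landsberg, \emph{Geometry and complexity theory}, Cambridge University Press, 2017.

\bibitem[LM25]{LM}
J.~M.~Landsberg and M.~Micha{\l}ek, \emph{Towards finding hay in a haystack: explicit tensors of border rank greater than $2.02m$ in $\CC^m\ot\CC^m\ot\CC^m$}, Theory of Computing (2025).

\bibitem[LO13]{LO}
J.~M.~Landsberg and G.~Ottaviani, \emph{Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. 192 (2013).

\bibitem[Lov26]{Lov}
B.~Lovitz, \emph{Explicit tensors beyond the linear flattening barrier}, arXiv:2610.08504.

\bibitem[Ma\'n26]{Man}
T.~Ma\'ndziuk, \emph{Border rank lower bounds beyond weak border apolarity}, arXiv:2609.12121.

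\bibitem[NZ96]{NZ}
N.~Nisan and D.~Zuckerman, \emph{Randomness is linear in space}, J. Comput. System Sci. 52 (1996).

\bibitem[WB05]{WB}
P.~Wocjan and T.~Beth, \emph{New construction of mutually unbiased bases in square dimensions}, Quantum Inf. Comput. 5 (2005).

\bibitem[Zuc97]{Zuc}
D.~Zuckerman, \emph{Randomness-optimal oblivious sampling}, Random Structures Algorithms 11 (1997).

\end{thebibliography}
\end{document}
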